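\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\ep}{\varepsilon}
\newcommand{\lep}{|\log\ep|}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\bd}{\mathbf d}
\newcommand{\bJ}{\mathbf J}
\newcommand{\one}{\mathbf 1}
\newcommand{\etd}{e^{2d}_\ep}
\newcommand{\p}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Nearly parallel vortex sheets]{Nearly Parallel Vortex Sheets in the Ginzburg-Landau Equations on Riemannian Manifolds}
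\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to $o(1)$, the Ginzburg-Landau energy of maps whose vorticity concentrates with multiplicity $n$ on a smooth minimal submanifold of codimension two. The ambient manifold has arbitrary dimension and metric. At the scale $\lep^{-1/2}$ the vorticity is the graph of an $n$-valued section of the normal bundle, which may branch. The $\Gamma$-limit is the sum of the second variation of area, a logarithmic repulsion between the sheets, and a renormalized energy of the outer field. Compactness can fail only along a nonzero $n$-valued section with nonpositive second variation. This extends a theorem of Contreras and Jerrard on straight filaments in a three-dimensional cylinder. As an application we obtain local minimizers with $n$ interacting vortex sheets.
\end{abstract}

\maketitle

\section{Introduction}

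Let $M$ be a compact Riemannian manifold of dimension $m+2\ge3$, possibly with boundary and corners. For $u\in H^1(M;\C)$ and $A\subset M$ we write
\[
F_\ep(u;A):=\int_A\frac12|du|^2+\frac1{4\ep^2}(1-|u|^2)^2,\qquad F_\ep(u):=F_\ep(u;M).
\]
To leading order, $F_\ep$ is $\pi\lep$ times the area, with multiplicity, of the set on which the vorticity $Ju=du^1\wedge du^2$ concentrates \cite{JSo,ABO}. This approximation cannot tell one sheet of multiplicity $n$ from $n$ nearby sheets, and it says nothing about how such sheets are arranged.

Contreras and Jerrard \cite{CJ} found the next terms when $M=\omega\times[0,L]\subset\R^3$ and the vorticity concentrates on the axis. The filaments then separate at the scale
\[
h=h_\ep:=\lep^{-1/2},
\]
and the rescaled curves $f_1,\dots,f_n$ carry the energy
$\pi\int_0^L(\frac12\sum|f_i'|^2-\sum_{i\ne j}\log|f_i-f_j|)$, which had been proposed in \cite{DK}. Jerrard and Smets \cite{JSm} refined these estimates and derived the associated dynamics. Helical solutions were constructed in \cite{DDMR}. Rom\'an, Sandier and Serfaty \cite{RSS} obtained an expansion of the same precision for curved filaments in the magnetic model near the first critical field. All of these results concern curves in three dimensions.

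On manifolds, solutions concentrating on a nondegenerate minimal submanifold are constructed in \cite{CoJS,DP}. Badran \cite{Ba} studies the renormalized energy of $S^1$-valued maps with a prescribed singular set of codimension two. The recent preprint \cite{AH} treats minimizers of the abelian Higgs energy near a minimal submanifold with multiplicity, and uses the multiple-valued Jacobi form that also appears below. That is a different functional, whose planar vortices have finite energy.

Here we prove the expansion of $F_\ep$ near an arbitrary smooth minimal submanifold $\Sigma^m\subset M$, closed or with free boundary, for every $m\ge1$ and every multiplicity $n\ge1$. Set
\begin{equation}\label{Gep}
G_\ep(u):=F_\ep(u)-|\Sigma|\big(n\pi\lep+\pi n(n-1)|\log h|+n\gamma\big),
\end{equation}
where $\gamma$ is the core constant of \cite{BBH}, recalled in \eqref{gamma}. We show that $G_\ep$ $\Gamma$-converges to $G_0(f)+W(u)$, with
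\begin{equation}\label{G0}
G_0(f):=\frac\pi2Q(f)-\pi\int_\Sigma\sum_{i\ne j}\log|f_i-f_j|\,d\sigma .
\end{equation}
Here $\sigma$ is the volume measure of $\Sigma$, $f$ is an $n$-valued normal section in the sense of Almgren, $Q$ is the second variation of area, and $W$ is the renormalized energy of the limiting map $u:M\setminus\Sigma\to S^1$.

\subsection{Solutions with clustered vortex sheets}

We begin with the application. The notation is explained in Section \ref{s.not}. In brief, $\cH_n$ and $\cU_n$ are the domains of $G_0$ and $W$. The quantity $\bd(u)$ is the distance from the vorticity of $u$ to $n\Sigma$, and $\bd_h(u,f)$ is its distance to the graph of $hf$, in units of $h$. We call $\Sigma$ \emph{$n$-stable} if $Q(f)>0$ for every nonzero $f\in\cH_n$.

\begin{theorem}\label{T.sol}
Assume that $\Sigma$ is $n$-stable and $\cU_n\neq\emptyset$. There is $\delta>0$ such that, for all small $\ep$, $F_\ep$ attains its minimum on $\{\bd(u)\le\delta\}$. Every minimizer $u_\ep$ is an $H^1$-local minimizer of $F_\ep$, and so solves
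\[
-\Delta u_\ep=\ep^{-2}(1-|u_\ep|^2)u_\ep
\]
with Neumann conditions on $\p M$. Moreover
\[
G_\ep(u_\ep)\to\min_{\cH_n}G_0+\min_{\cU_n}W .
\]
Every sequence $\ep\to0$ has a subsequence along which $\bd_h(u_\ep,f)\to0$ and $u_\ep\to u$ in $L^2(M)$, where $f$ minimizes $G_0$ and $u$ minimizes $W$.
\end{theorem}

Since $G_0(f)<\infty$, the $n$ sheets are distinct almost everywhere.

If $M$ and $\Sigma$ are closed and oriented and $n[\Sigma]=0$ in $H_m(M;\Z)$, then $\cU_n\ne\emptyset$. Indeed, the $n$th power of the line bundle dual to $\Sigma$ is then trivial, and one normalizes the $n$th power of a section defining $\Sigma$. By \eqref{jacobi} below, a closed totally geodesic $\Sigma$ in negative curvature is $n$-stable for every $n$. So Theorem \ref{T.sol} applies, for example, to each simple closed geodesic of a closed oriented hyperbolic $3$-manifold with finite first homology, for every multiple $n$ of the order of its class.

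\subsection{Definitions and notation}\label{s.not}

Throughout, $\Sigma$ is a compact $m$-dimensional submanifold with smooth, possibly empty, boundary and oriented normal bundle $N$. We are given a diffeomorphism $\Psi$ from $\{\xi\in N:|\xi|\le r_0\}$ onto a neighborhood of $\Sigma$ in $M$, equal to the identity to first order along the zero section. For closed $\Sigma$ in the interior of $M$ one takes the exponential map. If $\Sigma$ meets $\p M$ orthogonally along $\p\Sigma$, one takes the exponential map of a metric for which $\p M$ is totally geodesic. After reparametrizing, we assume that $\Psi$ gives normal coordinates on each fiber for its induced metric. We write $T_r$ for the image of $\{|\xi|<r\}$, and $T=T_{r_0}$. The radius $r_0\le1$ is fixed and small; see \eqref{Rbound}.

A \emph{chart} is an open cube $U\subset\R^m$ whose closure is smoothly embedded in $\Sigma$, together with an oriented orthonormal frame of $N$ over $\bar U$. Finitely many charts cover $\Sigma\setminus\p\Sigma$. A chart gives coordinates $(x,z)\in B_{r_0}\times U$ on $T$, where $x=|x|e^{i\theta}\in\R^2=\C$ and $B_r$ is the open disk of radius $r$ about $0$. In these coordinates the metric is
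\begin{gather*}
g^V(dx-b_kdz^k,\,dx-b_ldz^l)+g^H_{kl}\,dz^kdz^l,\\
g^V=I+O(|x|^2),\qquad b_k=\Gamma_k(z)x+O(|x|^2),\qquad g^H=g_\Sigma+O(|x|).
\end{gather*}
Put $w=(\det g^H/\det g_\Sigma)^{1/2}$. For a smooth section $f$ let $D_kf=\p_kf-\Gamma_kf$. The graph of $tf$ has area
\[
\int_\Sigma w(tf,z)\Big(1+\frac{t^2}2|Df|^2\Big)d\sigma+O(t^3).
\]
We always assume that $\Sigma$ is minimal. By the last formula this means that
\[
w=1+\tfrac12P_z(x,x)+O(|x|^3)
\]
for a quadratic form $P_z$, and the second variation is $\int_\Sigma|Df|^2+P(f,f)$. When $\Psi$ is the exponential map, $D$ is the normal connection and
\begin{equation}\label{jacobi}
P(x,x)=-|\langle \mathrm{II},x\rangle|^2-\sum_{k}\langle \mathrm{Rm}(e_k,x)x,e_k\rangle ,
\end{equation}
with $\mathrm{II}$ the second fundamental form and $(e_k)$ an orthonormal frame of $\Sigma$.

Let $\cA_n$ be the space of unordered $n$-tuples $p=\{p_1,\dots,p_n\}$ in $\R^2$. We write
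\[
d_\cA(p,q)=\min_{\varsigma\in S_n}\sum_i|p_i-q_{\varsigma(i)}|,\qquad \delta_{[p]}=\sum_i\delta_{p_i}.
\]
We denote by $\cH_n$ the set of $n$-valued sections of $N$ that belong to $H^1(U;\cA_n)$ in each chart (see Section \ref{s.multi}). For $f\in\cH_n$ we set
\[
Q(f):=\int_\Sigma\sum_i|Df_i|^2+P(f_i,f_i)\,d\sigma .
\]
For the exponential map this is the Jacobi functional of \cite{St}. Formula \eqref{G0} defines $G_0:\cH_n\to(-\infty,+\infty]$.

Let $\cU_n$ be the set of $u\in H^1_{loc}(M\setminus\Sigma;S^1)$ such that $\eta:=ue^{-in\theta}$ lies in $H^1(B_{r_0}\times U)$ in each chart. On $\cU_n$ we define
\[
W(u):=\lim_{\rho\to0}\Big(\frac12\int_{M\setminus T_\rho}|du|^2-\pi n^2|\Sigma|\,|\log\rho|\Big).
\]
The limit exists and is finite; see Section \ref{s.tube}.

Finally, let $J_zu:=\det\nabla_xu(\cdot,z)$ be the vorticity in the fiber over $z$. For a measure $\mu$ on $\R^2$ let
\[
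\|\mu\|_r:=\sup\Big\{\int\phi\,d\mu:\ \phi\in C_c^\infty(B_r),\ |\nabla\phi|\le1\Big\},\qquad\|\mu\|:=\|\mu\|_{r_0},
\]
and define
\[
\bd(u):=\int_\Sigma\|J_zu-n\pi\delta_0\|\,d\sigma,\qquad
\bd_\ell(u,f):=\frac1\ell\int_\Sigma\|J_zu-\pi\delta_{[\ell f(z)]}\|\,d\sigma .
\]
The energy density in a fiber is $\etd(u):=\frac12|\nabla_xu|^2+\frac1{4\ep^2}(1-|u|^2)^2$.

\subsection{Asymptotics of energy and vorticity}

Our main result is the following.

\begin{theorem}\label{T.main}
(a) Let $\ep\to0$ along a sequence, and assume that
\begin{equation}\label{hyp}
\bd(u_\ep)\to0,\qquad G_\ep(u_\ep)\le c_1 .
\end{equation}
Along a subsequence there are scales $\ell=\ell_\ep\to0$ and a section $f\in\cH_n$ such that $\bd_\ell(u_\ep,f)\to0$ and one of the following holds:
\begin{itemize}
\item[(i)] $\ell=h$, the maps $u_\ep$ converge in $L^2(M)$ to some $u\in\cU_n$, and
\[
G_0(f)+W(u)\le\liminf_{\ep\to0}G_\ep(u_\ep);
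\]
\item[(ii)] $\ell/h\to\infty$, $f\ne0$, and $Q(f)\le0$.
\end{itemize}

(b) For every $f\in\cH_n$ and $u\in\cU_n$ there are maps $u_\ep\to u$ in $L^2(M)$ with
\[
\bd_h(u_\ep,f)\to0,\qquad\limsup_{\ep\to0}G_\ep(u_\ep)\le G_0(f)+W(u).
\]

(c) In both cases of (a), let $v_\ep(y,z)=u_\ep(\ell y,z)$ in a chart. Then
\[
Jv_\ep\to\pi\Omega_f,\qquad \Omega_f:=\sum_i\delta_{f_i(z)}\,(dy^1-df_i^1)\wedge(dy^2-df_i^2).
\]
That is, $\star Jv_\ep$ converges to $\pi$ times the graph of $f$. The convergence holds in the flat norm of $B_R\times U$ for every $R$.

(d) In both cases of (a), let $S$ be a face of a chart. Assume that the traces of $u_\ep$ on the fibers over $S$ satisfy
\[
\int_S\int_{B_{r_0}}\etd(u_\ep)\le C\lep,\qquad \frac1\ell\|J_zu_\ep-\pi\delta_{[\ell f^0(z)]}\|\to0\ \text{ in measure on }S,
\]
for some $f^0:S\to\cA_n$. Then $f^0$ is the trace of $f$ on $S$.
\end{theorem}

In case (ii) we have $\bd(u_\ep)/h\to\infty$. So (i) holds whenever $\bd(u_\ep)\le Ch$. In particular, (a) and (b) give the $\Gamma$-convergence of $G_\ep$ to $G_0+W$ with no stability assumption. If $\Sigma$ is $n$-stable, then (i) holds for every sequence satisfying \eqref{hyp}.

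\begin{remark}
Let $M=\bar\omega\times\Sigma$, with $\omega\subset\R^2$ a smooth bounded domain containing $0$ and $\Sigma$ connected. Then $Q$ is the Dirichlet integral. Suppose that the hypotheses of (d) hold on some face with $h$ in place of $\ell$. In case (ii), $f$ would be constant with zero trace, which is impossible. Hence (i) holds.

Now take $\Sigma=[0,L]$ and minimize over $u$. This gives the $\Gamma$-convergence theorem \cite[Theorem 3]{CJ} under either of its two sets of hypotheses; the constant $\kappa_n$ there equals $n\gamma L+\min W$. Even in this case Theorem \ref{T.main} says more. The domain $\omega$ need not be simply connected, and (c) holds for all sequences of bounded $G_\ep$, whereas \cite{CJ} requires $G_\ep(u_\ep)\to G_0(f)$.
\end{remark}

\begin{remark}
For $m\ge2$ the sheets cannot in general be labelled. If $\Sigma$ is the unit disk of $\C$, then $f(z)=\{\pm\sqrt z\}$ has finite $G_0$ and no $H^1$ labelling.
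\end{remark}

\begin{remark}
Case (ii) does occur. Suppose that $\cU_n\neq\emptyset$ and that some $f\neq0$ has $Q(f)\le0$ and $G_0(f)<\infty$. Then $G_0(tf)\le G_0(f)$ for $t\ge1$. Applying (b) to $tf$, with $t\to\infty$ slowly, gives a sequence that satisfies \eqref{hyp} and has $\bd(u_\ep)/h\to\infty$. We do not prove that such an $f$, with $G_0(f)$ finite, exists whenever $n$-stability fails.

Ordinary strict stability does not exclude (ii). Take $\bar B_1\times\R$ with the metric $|dx|^2+(1-\frac12|x|^2)^2dz^2$, and identify $(x,z)$ with $(-x,z+1)$. For the axis, $Q(f)=\int_0^1\sum|f_i'|^2-|f_i|^2$. Single-valued sections are antiperiodic, so the axis is strictly stable. But $e^{2i\theta}\in\cU_2$, and $f=\{1,-1\}$ has $Q(f)<0$ and $G_0(f)<\infty$.
\end{remark}

\subsection{Outline of the paper}

From \cite{CJ} we take the plan of slicing, the planar lower bound (Lemma \ref{L.CJ}), and the idea of first blowing up at an auxiliary scale $\ell$. The treatment of exceptional slices and the compactness argument in \cite{CJ} rely on the base being an interval, and we replace both.

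We define $\ell$ by the $L^2$ size of the vorticity defect, as in Almgren's blow-up of area-minimizing currents \cite{Alm}. With this choice, Section \ref{s.2d} shows that all error terms are $O(\ell^2\lep)$. The curvature terms are controlled there by superposing lower bounds on concentric disks.

The key estimate is the translation bound \eqref{transl} of Section \ref{s.low}. It gives strong $L^2$ compactness of the rescaled vortex positions, and it makes the exceptional slices negligible. We then identify the limit by the product estimate of Sandier and Serfaty \cite{SS}, as was done for the three-dimensional cylinder in \cite[Proposition 2]{JSm}.

In Section \ref{s.up} we build the recovery sequence directly from $f$, with no smoothing and no labelling of the sheets. Theorem \ref{T.sol} is proved in Section \ref{s.sol}.

\section{Preliminaries}

\subsection{The energy in the tube}\label{s.tube}

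From now on, integrals over subsets of $T$ are taken with respect to $dx\,d\sigma$, except in $F_\ep$ and $\int|du|^2$. The Riemannian volume is $c\,dx\,d\sigma$, where $c=w\sqrt{\det g^V}$. The fields $X_k=\p_{z^k}+b_k\cdot\nabla_x$ are orthogonal to the fibers. With $a=c\,(g^V)^{-1}$ we therefore have
\begin{equation}\label{split}
F_\ep(u;T_r)=\int_{T_r}\etd(u)+\cR_\ep(u)+\frac12|d_Hu|^2,
\end{equation}
where $|d_Hu|^2:=c\,(g^H)^{kl}X_ku\cdot X_lu$ and
\[
\cR_\ep(u):=\frac12(a-I)^{ij}\p_{x^i}u\cdot\p_{x^j}u+(c-1)\frac{(1-|u|^2)^2}{4\ep^2}.
\]
By minimality, $a-I$ and $c-1$ are $O(|x|^2)$. We fix $C_0$ and $r_0$ so that
\begin{equation}\label{Rbound}
|\cR_\ep(u)|\le C_0|x|^2\etd(u),\qquad C_0r_0^2\le\tfrac14 .
\end{equation}
Since $\det a=w^2$, we have $\tr a=2w+O(|x|^4)$, and so
\begin{equation}\label{trace}
\tr(a-I)=P_z(x,x)+O(|x|^3).
\end{equation}

If $u(\cdot,z)$ is $S^1$-valued and has degree $n$ on $\p B_r$, then $\eta=ue^{-in\theta}$ has degree zero, and
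\begin{equation}\label{circle}
\frac12\int_{\p B_r}|\nabla_xu|^2=\frac{\pi n^2}r+\frac12\int_{\p B_r}|\nabla_x\eta|^2 .
\end{equation}
Also $X_k\theta$ is bounded. So for $u\in\cU_n$ we have $|\cR_\ep(u)|+|d_Hu|^2\le C(1+|\nabla\eta|^2)$. By \eqref{split} and \eqref{circle}, $W(u)$ is well defined and finite.

\subsection{Multiple-valued functions}\label{s.multi}

We use the following facts from \cite{DLS}. There is a bi-Lipschitz embedding $\iota$ of $\cA_n$ onto a closed subset of a Euclidean space, and $f\in H^1(U;\cA_n)$ if and only if $\iota\circ f\in H^1$. Traces are defined through $\iota$. Such an $f$ has a measurable labelling and is approximately differentiable a.e., with $\nabla f_i=\nabla f_j$ where $f_i=f_j$. The chain rule holds for smooth symmetric functions of $f_1,\dots,f_n$ with bounded derivatives.

The form $\Omega_f$ is closed. For Lipschitz $f$ this is \cite[Theorem 2.1]{DLS2}. In general, $f$ agrees with a $\lambda$-Lipschitz map $f^\lambda$ outside a set of measure $o(\lambda^{-2})$, and then $\Omega_{f^\lambda}\to\Omega_f$ in total variation as $\lambda\to\infty$.

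By Kantorovich duality,
\begin{equation}\label{dual}
\|\delta_{[p]}-\delta_{[q]}\|_r\le d_\cA(p,q),\quad\text{with equality if all $p_i,q_i$ lie in }B_{r/2}.
\end{equation}

\subsection{Known estimates}

Recall from \cite{BBH} that
\begin{equation}\label{gamma}
\gamma=\lim_{\kappa\to\infty}\Big(\min\Big\{\int_{B_\kappa}e_1^{2d}(v):v=e^{i\theta}\text{ on }\p B_\kappa\Big\}-\pi\log\kappa\Big).
\end{equation}
For large $\kappa$ the minimizer has the form $\varrho(|x|)e^{i\theta}$ with $0\le\varrho\le1$ \cite[Theorem 11.2]{PR}.

The next three lemmas are quoted. The first is \cite[Lemmas 1 and 2]{CJ} for the unit disk, and it rests on \cite{JSp}. The second follows from \cite[Theorem 2.1]{JSo}. We take the same exponent $\alpha\in(0,1)$ in both.

\begin{lemma}\label{L.CJ}
There are $\alpha,\beta>0$, depending on $n$, such that the following holds for small $\ep$. If $v\in H^1(B_1;\C)$ satisfies
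\[
\|Jv-n\pi\delta_0\|_1\le\tfrac14,\qquad\int_{B_1}\etd(v)\le\pi(n+\beta)\lep,
\]
then there are distinct $p_1,\dots,p_n\in B_1$ such that $\|Jv-\pi\delta_{[p]}\|_1\le\ep^\alpha$ and
\[
\int_{B_1}\etd(v)\ge n(\pi\lep+\gamma)-\pi\sum_{i\ne j}\log|p_i-p_j|+\pi\sum_{i,j}\log|1-p_i\bar p_j|-\ep^\alpha .
\]
\end{lemma}

\begin{lemma}\label{L.JS}
Let $O\subset\R^2$ be open with area at most $10$, let $v\in H^1(O;\C)$, and put $E=\int_O\etd(v)$. For small $\ep$ and $\psi\in C^{0,1}_c(O)$,
\[
\Big|\int\psi\,Jv\Big|\le C\|\psi\|_\infty\frac E\lep+C\ep^\alpha\|\psi\|_{C^{0,1}}(1+E),
\]
with $C$ independent of $O$.
\end{lemma}

\begin{lemma}[{\cite[Theorem 1]{SS}, \cite[Theorem 1.1]{ABO}}]\label{L.SS}
Let $O\subset\R^d$ be a bounded Lipschitz domain, and let $F_\ep(v_\ep;O)\le C\lep$ for the Euclidean metric. Along a subsequence, $Jv_\ep$ converges in distributions to a closed $2$-form $\bJ$ with measure coefficients, and $\star Jv_\ep\to\star\bJ$ in the flat norm of $O$. For all $X,Y\in C_c(O;\R^d)$,
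\[
\Big|\int\bJ(X,Y)\Big|^2\le\liminf_{\ep\to0}\frac1{\lep^2}\int|X\cdot\nabla v_\ep|^2\int|Y\cdot\nabla v_\ep|^2 .
\]
\end{lemma}

\section{Lower bounds for the energy in the fibers}\label{s.2d}

\subsection{A single fiber}

\begin{lemma}\label{L.fiber}
Let $\ep$ be small and $h\le r\le r_0$. Let $v\in H^1(B_r;\C)$ satisfy $s:=\|Jv-n\pi\delta_0\|_r\le r/4$.

(a) If $\int_{B_r}\etd(v)\le\pi(n+\beta)\log(r/\ep)$, there are $p_1,\dots,p_n\in B_{r/2}$ with
\[
\|Jv-\pi\delta_{[p]}\|_r\le\ep^\alpha,\qquad\Big|\pi\sum|p_i|-s\Big|\le\ep^\alpha .
\]

(b) In all cases,
\[
\int_{B_r}\etd(v)\ge n\pi\lep+\pi n^2\log r-\pi n(n-1)\log(s+h)-C .
\]

(c) If $r$ is fixed and $\|Jv_\ep-\pi\delta_{[hq]}\|_r=o(h)$ for some $q\in\cA_n$, then
\begin{multline*}
\liminf_{\ep\to0}\Big(\int_{B_r}\etd(v_\ep)-n\pi\lep-\pi n^2\log r+\pi n(n-1)\log h\Big)\\
\ge n\gamma-\pi\sum_{i\ne j}\log|q_i-q_j| .
\end{multline*}
\end{lemma}

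\begin{proof}
Under the hypothesis of (a), apply Lemma \ref{L.CJ} to $v(r\,\cdot)$ with parameter $\ep/r$ and scale back. This gives points $p_i\in B_r$ satisfying the first estimate. Testing with approximations of $r-|x|$ shows that $\|\delta_{[p]}-n\delta_0\|_r=\sum|p_i|$. The second estimate follows, and so does $p_i\in B_{r/2}$. Lemma \ref{L.CJ} also gives
\begin{multline*}
\int_{B_r}\etd(v)\ge n(\pi\lep+\gamma)+\pi n^2\log r-\pi\sum_{i\ne j}\log|p_i-p_j|\\
-Cr^{-2}\max|p_i|^2-(\ep/r)^\alpha .
\end{multline*}
Since $|p_i-p_j|\le s+h$, this proves (b). It also proves (c), because there $d_\cA(p,hq)=o(h)$ by \eqref{dual}.

If the hypothesis of (a) fails, the energy exceeds $n\pi\log(r/\ep)+\pi\beta\log(h/\ep)$. As $\log(h/\ep)\gg|\log h|$, both (b) and (c) are then immediate.
\end{proof}

\subsection{Weighted bounds in the tube}

Until the end of Section \ref{s.low}, $(u_\ep)$ satisfies \eqref{hyp}. Put
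\[
s_\ep(z):=\min\{1,\|J_zu_\ep-n\pi\delta_0\|\},\qquad E_\ep(z):=\int_{B_{r_0}}\etd(u_\ep(\cdot,z))\,dx .
\]
Let $\ell=\ell_\ep$ be any sequence such that
\begin{equation}\label{ell}
h\le\ell\to0,\qquad\int_\Sigma s_\ep^2\,d\sigma\le C\ell^2 .
\end{equation}
One such choice is $\ell^2=h^2+\int s_\ep^2$. We write
\[
K:=\ell^2\lep=(\ell/h)^2\ge1,\qquad A(r):=n\pi\lep+\pi n^2\log r-\pi n(n-1)\log\ell,
\]
\[
\xi_r(z):=\int_{B_r}\etd(u_\ep(\cdot,z))\,dx-A(r),\qquad\Xi(r):=\int_\Sigma\xi_r\,d\sigma .
\]
With this notation, \eqref{Gep} reads
\begin{equation}\label{budget}
F_\ep(u_\ep)-|\Sigma|A(r)=G_\ep(u_\ep)+|\Sigma|\Big(n\gamma-\pi n^2\log r+\frac\pi2n(n-1)\log K\Big).
\end{equation}

Let $\ell\le r\le r_0$. Where $4s_\ep\le r$, we use Lemma \ref{L.fiber}(b) and the inequality $\log t\le t$. Elsewhere we use $\xi_r\ge-A(r)\ge-C\lep$. This gives
\begin{equation}\label{xi}
\xi_r\ge-C\Big(1+\frac{s_\ep}\ell\Big)-C\lep\,\one_{\{4s_\ep>r\}},
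\end{equation}
and hence, by \eqref{ell},
\begin{equation}\label{Xi}
\Xi(r)\ge-C-C\lep\,\sigma(\{4s_\ep>r\}).
\end{equation}

\begin{lemma}\label{L.weight}
If $R\ge1$ and $R\ell<\rho\le r_0$, then
\begin{multline*}
\int_{T_\rho}\big(1-2C_0|x|^2\one_{\{|x|>R\ell\}}\big)\etd(u_\ep)-|\Sigma|A(\rho)\\
\ge(1-2C_0\rho^2)\,\Xi(\rho)-C\rho^2-CK\int_{\{4s_\ep>R\ell\}}\frac{s_\ep^2}{\ell^2}\,d\sigma ,
\end{multline*}
with $C$ independent of $R$ and $\rho$.
\end{lemma}

\begin{proof}
Consider the measure $\lambda=2C_0(R\ell)^2\delta_{R\ell}+4C_0r\,dr$ on $[R\ell,\rho)$. Its mass is $2C_0\rho^2$, and the weight in the statement equals $1-2C_0\rho^2+\lambda(\{r\ge|x|\})$. So the left-hand side equals
\[
(1-2C_0\rho^2)\,\Xi(\rho)+\int\Big(\Xi(r)-\pi n^2|\Sigma|\log\frac\rho r\Big)d\lambda(r).
\]
Insert \eqref{Xi}. The conclusion follows from Fubini's theorem and the bounds
\[
\int\Big(1+\log\frac\rho r\Big)d\lambda\le C\rho^2,\qquad\lambda(\{r<4s\})\le32C_0s^2\one_{\{4s>R\ell\}} .\qedhere
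\]
\end{proof}

\begin{proposition}\label{P.apriori}
We have
\begin{equation}\label{ap1}
\int_T|d_Hu_\ep|^2+\int_T|x|^2\etd(u_\ep)+\int_\Sigma|\xi_{r_0}|\,d\sigma\le CK .
\end{equation}
Consequently $E_\ep/\lep\to n\pi$ in $L^1(\Sigma)$ and, in each chart,
\begin{equation}\label{ap2}
\int_{B_{r_0}\times U}|\nabla_zu_\ep|^2\le CK,\qquad\int_U\Big(E_\ep-\pi\big(n+\tfrac\beta2\big)\lep\Big)_+\le CK .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{Rbound},
\[
\etd+\cR_\ep\ge\big(1-2C_0|x|^2\one_{\{|x|>\ell\}}\big)\etd+C_0|x|^2\etd-2C_0\ell^2\etd .
\]
The last term has integral $O(K)$, since $F_\ep(u_\ep)\le C\lep$. Now use \eqref{split}, \eqref{budget}, and Lemma \ref{L.weight} with $R=1$ and $\rho=r_0$. We get
\[
(1-2C_0r_0^2)\,\Xi(r_0)+C_0\int_T|x|^2\etd(u_\ep)+\frac12\int_T|d_Hu_\ep|^2\le CK .
\]
By \eqref{xi} and \eqref{ell}, the negative part of $\xi_{r_0}$ has integral at most $CK$. This proves \eqref{ap1}. The remaining claims follow because $|\p_{z^k}u|\le|X_ku|+C|x||\nabla_xu|$, $A(r_0)=n\pi\lep+O(\log\lep)$, and $K=o(\lep)$.
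\end{proof}

\section{Compactness and the lower bound}\label{s.low}

\subsection{Comparing two fibers}

The next lemma assumes nothing about the vortices in the intermediate fibers. Its proof uses an anisotropic rescaling of the kind found in \cite{Je,SS}.

\begin{lemma}\label{L.two}
Let $\Lambda\ge1$, and let $\ep$ be small depending on $\Lambda$. Let $v\in H^1(B_{r_0}\times(0,1);\C)$ have traces $v^0,v^1\in H^1(B_{r_0})$ at the two ends. Put $E(t)=\int_{B_{r_0}}\etd(v(\cdot,t))$ and assume that
\begin{equation}\label{Lam}
E(0)+E(1)+\int_0^1E(t)\,dt\le\Lambda\lep .
\end{equation}
Then, with $C$ independent of $\Lambda$,
\[
\min\{1,\|Jv^1-Jv^0\|\}^2\le\frac{C\Lambda}\lep\int|\p_tv|^2+\ep^{\alpha/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $\int|\p_tv|^2\le\Lambda\lep$. Put
\[
\delta=\ep^{\alpha/2},\qquad\lambda=\max\Big\{\delta,\Big(\frac1{\Lambda\lep}\int|\p_tv|^2\Big)^{1/2}\Big\}\le1 .
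\]
Define $\tilde v(x,t)=v(x,t/\lambda)$ for $0\le t\le\lambda$. Extend it by $v^0$ for $-\lambda<t<0$ and by $v^1$ for $\lambda<t<2\lambda$. The three-dimensional energy of $\tilde v$ is at most
\[
\lambda\Lambda\lep+\frac1{2\lambda}\int|\p_tv|^2\le2\lambda\Lambda\lep .
\]

Let $\phi\in C_c^\infty(B_{r_0})$ with $|\nabla\phi|\le1$. By a slight contraction followed by mollification we find $\phi_\delta\in C_c^\infty(B_{r_0})$ with
\[
|\phi-\phi_\delta|\le C\delta,\qquad|\nabla\phi_\delta|\le C,\qquad|\nabla^2\phi_\delta|\le C/\delta .
\]
Since $|Jv^j|\le\etd(v^j)$, replacing $\phi$ by $\phi_\delta$ changes $\int\phi(Jv^1-Jv^0)$ by at most $C\delta\Lambda\lep$.

Take $\chi\in C_c^\infty(-\lambda,2\lambda)$ with $0\le\chi\le1$, $\chi=1$ on $[0,\lambda]$, and $|\chi'|\le C/\lambda$. The form $J\tilde v$ is closed, and $\p_t\tilde v=0$ outside $[0,\lambda]$. Hence
\[
\int\phi_\delta(Jv^1-Jv^0)\,dx=\iint\chi\,\p_1\phi_\delta\,J\tilde v(\p_2,\p_t)+\chi\,\p_2\phi_\delta\,J\tilde v(\p_t,\p_1)\,dx\,dt .
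\]
Apply Lemma \ref{L.JS} on the planes $x^1=\text{const}$ for the first term, and on the planes $x^2=\text{const}$ for the second. After integration, the right-hand side is bounded in absolute value by $C\lambda\Lambda+C\ep^\alpha\delta^{-1}\Lambda\lep$. Thus $\|Jv^1-Jv^0\|\le C\lambda\Lambda+C\delta\Lambda\lep$, and the lemma follows.
\end{proof}

\subsection{Strong compactness}

\begin{proposition}\label{P.comp}
Along a subsequence there is an $n$-valued section $f$ of class $L^2$ such that
\[
\bd_\ell(u_\ep,f)\to0,\qquad \frac{s_\ep}\ell\to\pi\sum_i|f_i|\quad\text{in }L^2(\Sigma).
\]
\end{proposition}

\begin{proof}
By \eqref{dual} the first property determines $f$, so it suffices to work in one chart.

\step1 For $\zeta\in\R^m$ let $U_\zeta=U\cap(U-\zeta)$. We claim that, for all small $t>0$,
\begin{equation}\label{transl}
\limsup_{\ep\to0}\ \sup_{|\zeta|\le t}\ \frac1{\ell^2}\int_{U_\zeta}\min\{1,\|J_{z+\zeta}u_\ep-J_zu_\ep\|\}^2\,dz\le Ct .
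\end{equation}
For a.e.\ $z\in U_\zeta$ we apply Lemma \ref{L.two} to $v(x,\tau)=u_\ep(x,z+\tau\zeta)$, with $\Lambda=1/t\ge6\pi(n+\beta)$.

Let $E^+$ be the second integrand in \eqref{ap2}. If \eqref{Lam} fails at $z$, then
\[
E^+(z)+E^+(z+\zeta)+\int_0^1E^+(z+\tau\zeta)\,d\tau\ge\tfrac12\Lambda\lep .
\]
By \eqref{ap2}, these points form a set of measure at most $CK/(\Lambda\lep)=Ct\ell^2$. By Lemma \ref{L.two} and \eqref{ap2}, the other points contribute to the integral at most
\[
C\Lambda t^2K/\lep+C\ep^{\alpha/2}=Ct\ell^2+o(\ell^2).
\]
This proves \eqref{transl}.

\step2 We use the Kolmogorov-Riesz criterion in the following form. A bounded sequence $(g_\ep)$ in $L^2(U)$ is precompact if
\[
\lim_{t\to0}\limsup_{\ep\to0}\sup_{|\zeta|\le t}\int_{U_\zeta}|g_\ep(z+\zeta)-g_\ep(z)|^2dz=0 ,
\]
because $g_\ep$ is then close to its averages over a fine grid of subcubes. By \eqref{ell} and \eqref{transl} this applies to $s_\ep/\ell$. In particular the functions $(s_\ep/\ell)^2$ are uniformly integrable.

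\step3 Let
\[
\cG_\ep:=\{z\in U:\ s_\ep\le r_0/4,\ E_\ep\le\pi(n+\beta)\log(r_0/\ep)\}.
\]
By \eqref{ell} and \eqref{ap2}, $|U\setminus\cG_\ep|\le C\ell^2$. For $z\in\cG_\ep$ let $p(z)$ be given by Lemma \ref{L.fiber}(a). If we allow errors $2\ep^\alpha$, we can take $p(z)$ from a fixed countable set, and so make it measurable. Put $q_\ep=p/\ell$ on $\cG_\ep$ and $q_\ep=0$ elsewhere.

On $\cG_\ep$ we have $\pi\sum|q_{\ep,i}|=s_\ep/\ell+o(1)$ uniformly. So the functions $d_\cA(q_\ep,0)^2$ are uniformly integrable. If $z$ and $z+\zeta$ lie in $\cG_\ep$, then \eqref{dual} gives
\[
\pi\ell\,d_\cA(q_\ep(z+\zeta),q_\ep(z))\le\min\{1,\|J_{z+\zeta}u_\ep-J_zu_\ep\|\}+4\ep^\alpha .
\]
The other $z\in U_\zeta$ form a set of measure $O(\ell^2)$, which is negligible by uniform integrability. Hence the criterion of Step 2 applies to $\iota\circ q_\ep$. Along a subsequence, $d_\cA(q_\ep,f)\to0$ in $L^2(U)$ for some $f$. By Step 2 it follows that $s_\ep/\ell\to\pi\sum|f_i|$ in $L^2(U)$.

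\step4 On $\cG_\ep$,
\[
\ell^{-1}\|J_zu_\ep-\pi\delta_{[\ell f]}\|\le\pi d_\cA(q_\ep,f)+o(1).
\]
In every fiber, Lemma \ref{L.JS} gives $\|J_zu_\ep-\pi\delta_{[\ell f]}\|\le C(1+E_\ep/\lep)$. By \eqref{ap2}, the integral of this bound over $U\setminus\cG_\ep$ is $O(\ell^2)$. Therefore $\bd_\ell(u_\ep,f)\to0$.
\end{proof}

\subsection{Identifying the sheets}

\begin{proposition}\label{P.id}
The section $f$ belongs to $\cH_n$. Along a further subsequence, for every $\rho\le r_0$ and all but countably many $R$,
\begin{align}
\liminf_{\ep\to0}\frac1K\int_{T_\rho}|d_Hu_\ep|^2&\ge\pi\int_\Sigma\sum_i|Df_i|^2\,d\sigma,\label{kin}\\
\lim_{\ep\to0}\frac1K\int_{T_{R\ell}}\cR_\ep(u_\ep)&=\frac\pi2\int_\Sigma\sum_{|f_i|<R}P(f_i,f_i)\,d\sigma .\label{pot}
\end{align}
\end{proposition}

\begin{proof}
Fix a chart. Let $v_\ep(y,z)=u_\ep(\ell y,z)$ and $\ep'=\ep/\ell$, so that $|\log\ep'|/\lep\to1$. By Proposition \ref{P.apriori}, on $B_{r_0/\ell}\times U$ we have
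\begin{equation}\label{vbound}
\frac1\lep\int e^{2d}_{\ep'}(v_\ep)\,dy\,dz\to n\pi|U|,\qquad\frac1\lep\int|\nabla_zv_\ep|^2dy\,dz\le C .
\end{equation}
So Lemma \ref{L.SS} applies on each $B_R\times U$, and gives a limit $\bJ$ on $\R^2\times U$. By Proposition \ref{P.comp},
\[
\bJ(\p_{y^1},\p_{y^2})=\pi\mu,\qquad\mu:=\delta_{[f(z)]}\otimes dz .
\]
Put $\hat X_k=\p_{z^k}+(\Gamma_ky)\cdot\nabla_y$. Passing to a subsequence, let $\tau_{ij}$, $\tau_0$ and $\nu_{kl}$ be the local weak limits, as measures, of
\[
\frac{\p_{y^i}v_\ep\cdot\p_{y^j}v_\ep}\lep,\qquad\frac{(1-|v_\ep|^2)^2}{4\ep'^2\lep},\qquad\frac{\hat X_kv_\ep\cdot\hat X_lv_\ep}\lep .
\]

\step1 Let $e\in\R^2$ be a unit vector and $\chi\in C_c(\R^2\times U)$. Lemma \ref{L.SS} with $X=\chi e$ and $Y=\chi e^\perp$ gives
\[
\pi\int\chi^2d\mu\le\Big(\int\chi^2d\tau(e,e)\int\chi^2d\tau(e^\perp,e^\perp)\Big)^{1/2}\le\frac12\int\chi^2d(\tr\tau).
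\]
By \eqref{vbound}, the mass of $\tau_0+\frac12\tr\tau$ is at most $n\pi|U|$, which is the mass of $\pi\mu$. So equality holds throughout, for every $e$ and $\chi$. Hence
\begin{equation}\label{equi}
\tau_{ij}=\pi\delta_{ij}\mu,\qquad\tau_0=0 .
\end{equation}
Moreover no mass escapes to the boundary or to infinity. These two limits may therefore be tested against bounded functions that are continuous $\mu$-a.e.

On $B_R\times U$, the coefficients $\ell^{-2}(a-I)(\ell y,z)$ and $\ell^{-2}(c-1)(\ell y,z)$ converge uniformly. By \eqref{trace}, the limit of the first has trace $P_z(y,y)$. With a partition of unity on $\Sigma$, \eqref{equi} now gives \eqref{pot} whenever $\mu(\p B_R\times U)=0$ in each chart used.

\step2 We have $(X_ku_\ep)(\ell y,z)=\hat X_kv_\ep+O(\ell|y|^2|\nabla_yv_\ep|)$. By \eqref{vbound} the error is $o(\lep^{1/2})$ in $L^2(B_R\times U)$ for every $R$. Thus, for open $U'\subset U$,
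\begin{equation}\label{nu}
\liminf_{\ep\to0}\frac1K\int_{B_\rho\times U'}|d_Hu_\ep|^2\ge\int_{\R^2\times U'}g_\Sigma^{kl}\sqrt{\det g_\Sigma}\,d\nu_{kl}.
\end{equation}
By \eqref{ap1}, the measures $\nu_{kl}$ are finite.

Let $e=e^k(z)\p_{z^k}$ be smooth, and let $Y$ be a continuous field in the $y$ directions. Lemma \ref{L.SS} and \eqref{equi} give
\[
\Big|\int\chi^2\,\bJ(e^k\hat X_k,Y)\Big|^2\le\pi\int\chi^2e^ke^l\,d\nu_{kl}\int\chi^2|Y|^2d\mu .
\]
By the Riesz representation theorem there are $V_k\in L^2(\mu;\R^2)$ with
\[
\bJ(\hat X_k,Y)=\pi\det(Y,V_k)\,\mu,\qquad\pi|e^kV_k|^2\mu\le e^ke^l\nu_{kl}.
\]
Summing over an orthonormal frame of $\Sigma$, we get
\begin{equation}\label{V}
\pi g_\Sigma^{kl}\,V_k\cdot V_l\,\mu\le g_\Sigma^{kl}\nu_{kl}.
\end{equation}

\step3 Put $Z_k=V_k+\Gamma_ky$. Since $f\in L^2$, we have $Z_k\in L^2(\mu;\R^2)$, and
\begin{equation}\label{mixed}
\bJ(\p_{z^k},Y)=\pi\det(Y,Z_k)\,\mu .
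\end{equation}
The identity $d\bJ=0$ now gives $\p_{z^k}\mu+\operatorname{div}_y(Z_k\mu)=0$. That is, for $\phi\in C_c^\infty(\R^2)$,
\begin{equation}\label{cont}
\p_k\sum_i\phi(f_i)=\sum_i\nabla\phi(f_i)\cdot Z_k(f_i,z)\quad\text{in distributions on }U.
\end{equation}

Let $\psi=\sum_{i,k}|Z_k(f_i,z)|\in L^2(U)$. There is a countable family of $1$-Lipschitz functions $\phi\in C_c^\infty(\R^2)$ such that $d_\cA(p,q)=\sup_\phi\sum_i(\phi(p_i)-\phi(q_i))$ for all $p,q$. For fixed $q$, the $L^2$ function $d_\cA(f,q)$ is thus a countable supremum of functions whose gradients are bounded by $\psi$. So its own gradient is bounded by $\psi$. Each component $\iota^j\circ f$ is the infimum of $\iota^j(q)+Cd_\cA(f,q)$ over a countable dense set of $q$. Hence $f\in H^1(U;\cA_n)$.

Now compare \eqref{cont} with the chain rule, for a countable $C^1$-dense set of $\phi$. Since $\nabla f_i=\nabla f_j$ where $f_i=f_j$, we obtain
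\begin{equation}\label{Z}
Z_k(f_i(z),z)=\p_kf_i(z),\qquad V_k(f_i(z),z)=D_kf_i(z)\qquad\text{for a.e. }z .
\end{equation}
Cover $\Sigma$, up to a null set, by finitely many disjoint open sets $U'$, each inside a chart. Then \eqref{nu}, \eqref{V} and \eqref{Z} give \eqref{kin}.
\end{proof}

\subsection{Proof of parts (a) and (d) of Theorem \ref{T.main}}

\begin{proof}[Proof of (a)]
We may assume that $G_\ep(u_\ep)$ converges in $[-\infty,c_1]$.

\step1 Fix $\rho\le r_0$. By \eqref{split} and \eqref{Rbound},
\[
F_\ep(u_\ep;T_\rho)\ge\int_{T_\rho}\big(1-2C_0|x|^2\one_{\{|x|>R\ell\}}\big)\etd(u_\ep)+\int_{T_{R\ell}}\cR_\ep(u_\ep)+\frac12\int_{T_\rho}|d_Hu_\ep|^2 .
\]
Apply Lemma \ref{L.weight} and Proposition \ref{P.id}, and let $R\to\infty$ after $\ep\to0$. The last integral in Lemma \ref{L.weight} vanishes in this limit, because $s_\ep/\ell$ converges in $L^2$. For any $\ell$ satisfying \eqref{ell} we conclude that
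\begin{equation}\label{master}
F_\ep(u_\ep;T_\rho)-|\Sigma|A(\rho)\ge(1-2C_0\rho^2)\,\Xi(\rho)-C\rho^2+K\Big(\frac\pi2Q(f)-o(1)\Big).
\end{equation}

\step2 Suppose first that $h^{-2}\int s_\ep^2\to\infty$ along a subsequence. Take $\ell^2=h^2+\int s_\ep^2$, so that $K\to\infty$. Proposition \ref{P.comp} gives $\pi^2\int(\sum|f_i|)^2=1$, so $f\ne0$. By uniform integrability, $\sigma(\{4s_\ep>r_0\})=o(\ell^2)$. Hence $\Xi(r_0)\ge-o(K)$ by \eqref{Xi}. For $\rho=r_0$, the left-hand side of \eqref{master} is at most $C+C\log K$ by \eqref{budget}. Dividing by $K$ gives $Q(f)\le0$. This is case (ii).

\step3 Otherwise $\ell=h$ satisfies \eqref{ell}, and $K=1$. Along a subsequence, $\|J_zu_\ep-\pi\delta_{[hf(z)]}\|=o(h)$ for a.e.\ $z$. By \eqref{xi},
\[
\xi_\rho\ge-C_\rho(1+s_\ep^2/h^2),
\]
and the right-hand side converges in $L^1(\Sigma)$. Fatou's lemma and Lemma \ref{L.fiber}(c) therefore give
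\[
\liminf_{\ep\to0}\Xi(\rho)\ge\mathcal I:=n\gamma|\Sigma|-\pi\int_\Sigma\sum_{i\ne j}\log|f_i-f_j|\,d\sigma>-\infty .
\]
Combining this with \eqref{budget} and \eqref{master}, we get
\begin{multline}\label{final}
\lim_{\ep\to0}G_\ep(u_\ep)+n\gamma|\Sigma|\ge(1-2C_0\rho^2)\,\mathcal I+\frac\pi2Q(f)-C\rho^2\\
+\limsup_{\ep\to0}F_\ep(u_\ep;M\setminus T_\rho)-\pi n^2|\Sigma|\,|\log\rho| .
\end{multline}
In particular $\mathcal I<\infty$, and
\begin{equation}\label{outer}
\limsup_{\ep\to0}F_\ep(u_\ep;M\setminus T_\rho)\le\pi n^2|\Sigma|\,|\log\rho|+C
\end{equation}
with $C$ independent of $\rho$.

\step4 By \eqref{outer} and the $L^4$ bound on $u_\ep$, a subsequence converges in $L^2(M)$, and weakly in $H^1_{loc}(M\setminus\Sigma)$, to an $S^1$-valued map $u$.

Let $\phi=\phi(|x|)\in C_c^\infty(B_{r_0})$ be constant near $0$. Write $j(u)=\operatorname{Im}(\bar u\nabla_xu)$. Then
\[
\int\phi\,J_zu_\ep\,dx=-\frac12\int\nabla^\perp\phi\cdot j(u_\ep)\,dx .
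\]
Integrate this against a test function of $z$ and let $\ep\to0$. For a.e.\ $z$ we find
\[
n\phi(0)=-\int\phi'(r)\deg(u(\cdot,z);\p B_r)\,dr .
\]
So the degree equals $n$ for a.e.\ $(r,z)$. Now \eqref{split}, \eqref{Rbound}, \eqref{circle} and \eqref{outer} show that
\[
\int_{T\setminus T_\rho}|\nabla_x\eta|^2+|d_Hu|^2\le C\qquad\text{for all }\rho .
\]
As $X_k\theta$ is bounded, $\nabla\eta$ is square integrable off $\Sigma$ in each chart. Since $\eta$ is bounded and $\Sigma$ has zero capacity, $u\in\cU_n$. Finally, use lower semicontinuity on $M\setminus T_\rho$ in \eqref{final} and let $\rho\to0$. This proves the inequality in (i).
\end{proof}

\begin{proof}[Proof of (d)]
Write $U=S\times(0,1)$ and $z=(z',t)$, with $S$ at $t=0$. Along a subsequence, for a.e.\ $t$, both
\[
\frac{E_\ep(\cdot,t)}\lep-n\pi\qquad\text{and}\qquad\frac1\ell\|J_{(\cdot,t)}u_\ep-\pi\delta_{[\ell f(\cdot,t)]}\|
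\]
tend to zero in $L^1(S)$. Fix such a $t$ and $\Lambda\ge1$, and apply Lemma \ref{L.two} to $v(x,\tau)=u_\ep(x,z',\tau t)$.

For small $\ep$, the left-hand side of \eqref{Lam} has integral over $S$ at most $C\lep$, with $C$ independent of $t$. So \eqref{Lam} fails only on a set of measure at most $C/\Lambda$. Also $\int_S\int|\p_\tau v|^2\le CtK$ by \eqref{ap2}. Hence
\[
\int_S\min\Big\{1,\frac1\ell\|J_{(z',t)}u_\ep-J_{(z',0)}u_\ep\|\Big\}^2dz'\le\frac C\Lambda+C\Lambda t+o(1).
\]
By \eqref{dual}, the left-hand side converges to $\int_S\min\{1,\pi d_\cA(f(z',t),f^0(z'))\}^2dz'$. Let $t\to0$ and then $\Lambda\to\infty$.
\end{proof}

\section{The full vorticity and the upper bound}\label{s.up}

\subsection{Convergence of the full vorticity}

\begin{proof}[Proof of part (c) of Theorem \ref{T.main}]
We keep the notation of Proposition \ref{P.id}. By \eqref{mixed} and \eqref{Z}, the closed form $\bJ-\pi\Omega_f$ has only components $dz^k\wedge dz^l$. Closedness forces these components to be independent of $y$.

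On the other hand, they have finite mass on $\R^2\times U$. For $\Omega_f$ this holds because $\nabla f\in L^2$. For $\bJ$ it follows from Lemma \ref{L.SS} and the second bound in \eqref{vbound}. A finite measure that is invariant under all translations in $y$ vanishes, so $\bJ=\pi\Omega_f$. Flat convergence is part of Lemma \ref{L.SS}.
\end{proof}

\subsection{A recovery sequence}

\begin{proof}[Proof of part (b) of Theorem \ref{T.main}]
We assume that $G_0(f)<\infty$. Otherwise only the convergence needs proof, and the argument for it below does not use this assumption.

\step1 We first reduce to bounded $f$. For $t\ge1$ let $\Theta_t(x)=x(1+|x|^2/t^2)^{-1/2}$. This map commutes with rotations and satisfies
\[
(1+|x|+|x'|)^{-3}|x-x'|\le|\Theta_t(x)-\Theta_t(x')|\le|x-x'| .
\]
By dominated convergence, the bounded sections $\{\Theta_t(f_i)\}$ converge to $f$ in $L^2$ as $t\to\infty$, and their energies converge to $G_0(f)$. Also
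\[
\bd_h(v,f)\le\bd_h(v,\tilde f)+\pi\int_\Sigma d_\cA(f,\tilde f)\,d\sigma
\]
for all $v$ and $\tilde f$. By a diagonal argument it suffices to treat bounded $f$, and to prove the upper bound with an error $n|\Sigma|\delta$ for an arbitrary $\delta>0$.

\step2 Smoothing the minimizer in \eqref{gamma}, we obtain $\kappa>0$ and a smooth map $\Phi=\varrho(|x|)e^{i\theta}$ with $0\le\varrho\le1$, $\varrho=1$ outside $B_\kappa$, and
\[
\int_{B_\kappa}e_1^{2d}(\Phi)\le\pi\log\kappa+\gamma+\delta .
\]
Put
\[
p_i=hf_i(z),\qquad\Phi_i=\Phi\Big(\frac{x-p_i}\ep\Big),\qquad\Pi_\ep=\prod_i\Phi_i,\qquad\theta_i=\arg(x-p_i).
\]
The map $\Pi_\ep$ is a smooth symmetric function of the $f_i$, so it is of class $H^1$. Let $R=2\sup|f_i|+1$. For $|x|\ge Rh$ and small $\ep$,
\[
\Pi_\ep=e^{in\theta}e^{i\psi_\ep},\qquad\psi_\ep:=\sum_i\arg(1-p_i/x).
\]
Choose a cutoff $\chi(|x|)$ equal to $1$ on $T_{r_0/2}$ and compactly supported in $T$. Define
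\[
u_\ep:=\eta\,\Pi_\ep\quad\text{in }T_{r_0/2},\qquad u_\ep:=u\,e^{i\chi\psi_\ep}\quad\text{in }M\setminus T_{r_0/2}.
\]
This does not depend on the frame of $N$, because $\Phi$ is equivariant. We have $|u_\ep|\le1$. For each $\rho>0$, on $M\setminus T_\rho$ we have $|u_\ep|=1$ for small $\ep$ and $u_\ep\to u$ in $H^1$. In particular $u_\ep\to u$ in $L^2(M)$.

For a.e.\ $z$ we can write $\eta(\cdot,z)=e^{i\varphi}$ with $\varphi\in H^1(B_{r_0})$. Let $\cC=\bigcup_iB(p_i,\kappa\ep)$ be the union of the cores. The field $j(u_\ep)/|u_\ep|^2$ has curl $2\pi\delta_{[p]}$, and it agrees with $j(u_\ep)$ outside $\cC$. Hence
\[
\|J_zu_\ep-\pi\delta_{[p]}\|\le\frac12\int_\cC\Big(\sum_i|\nabla\theta_i|+|\nabla\varphi|\Big)\le C\ep\,(1+\|\nabla\varphi\|_{L^2}),
\]
and so $\bd_h(u_\ep,f)\to0$.

\step3 Fix $\rho\le r_0/2$, and define $A(\rho)$, $\xi_\rho$ and $\Xi(\rho)$ as in Section \ref{s.2d}, with $\ell=h$. We claim that
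\begin{equation}\label{up1}
\limsup_{\ep\to0}\Xi(\rho)\le n|\Sigma|(\gamma+\delta)-\pi\int_\Sigma\sum_{i\ne j}\log|f_i-f_j|\,d\sigma+\frac12\int_{T_\rho}|\nabla_x\eta|^2 .
\end{equation}

Outside $\cC$ we have $\etd(u_\ep)=\frac12|\sum\nabla\theta_i+\nabla\varphi|^2$. The integral of $\nabla\theta_i\cdot\nabla\varphi$ over an annulus centered at $p_i$ vanishes, and $|\nabla\theta_i|\le1/(\kappa\ep)$ outside the $i$th core. Therefore
\[
\int_{B_\rho\setminus\cC}\nabla\theta_i\cdot\nabla\varphi=\int_{B_\rho\setminus B(p_i,\rho/2)}\nabla\theta_i\cdot\nabla\varphi+O\big(\|\nabla\varphi\|_{L^2(\cC)}\big).
\]
This is at most $C\|\nabla\varphi\|_{L^2}$ in absolute value, uniformly in $z$. For fixed $z$ it tends to $\int_{B_\rho\setminus B_{\rho/2}}\nabla\theta\cdot\nabla\varphi=0$.

On $\cC$ we have $\etd(u_\ep)\le C\ep^{-2}+|\nabla\varphi|^2$. Moreover, for $i\ne j$,
\[
\int_{B_\rho\setminus\cC}|\nabla\theta_i|^2\le2\pi\lep+C,\qquad\int_{B_\rho}|\nabla\theta_i||\nabla\theta_j|\le-2\pi\log|p_i-p_j|+C .
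\]
Together these bounds give
\[
\xi_\rho(z)\le C(1+\|\nabla\varphi\|_{L^2}^2)-\pi\sum_{i\ne j}\log|f_i-f_j| ,
\]
and the right-hand side is integrable on $\Sigma$.

Now fix $z$ such that the $f_i(z)$ are distinct, as is true a.e. For small $\ep$ the cores are disjoint. On the $i$th core, $u_\ep$ is $\Phi_i$ times a unimodular factor whose Dirichlet integral there tends to zero. So each core contributes at most $\pi\log\kappa+\gamma+\delta+o(1)$. Green's formula for $\sum\log|x-p_i|$ gives
\[
\frac12\int_{B_\rho\setminus\cC}\Big|\sum_i\nabla\theta_i\Big|^2=n\pi\log\frac1{\kappa\ep}+\pi n^2\log\rho-\pi\sum_{i\ne j}\log|p_i-p_j|+o(1).
\]
Hence
\[
\limsup_{\ep\to0}\xi_\rho(z)\le n(\gamma+\delta)-\pi\sum_{i\ne j}\log|f_i-f_j|+\frac12\int_{B_\rho}|\nabla\varphi|^2 ,
\]
and \eqref{up1} follows from Fatou's lemma.

\step4 We claim that
\begin{equation}\label{up2}
\limsup_{\ep\to0}\int_{T_\rho}\cR_\ep(u_\ep)+\frac12|d_Hu_\ep|^2\le\frac\pi2Q(f)+C\int_{T_\rho}(1+|\nabla\eta|^2),
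\end{equation}
with $C$ independent of $\rho$. We will use
\[
|\nabla_x\Phi_i|\le\frac C{\max\{|x-p_i|,\ep\}},\qquad X_k\Pi_\ep=\sum_i(b_k-h\p_kf_i)\cdot\nabla_x\Phi_i\prod_{j\ne i}\Phi_j .
\]

On $T_\rho\setminus T_{Rh}$ the integrand in \eqref{up2} is at most
\[
C\big(1+|\nabla\eta|^2+h^2|\nabla f|^2|x|^{-2}\big).
\]
The last term has integral $O(h^2|\log h|)$. So this region accounts for the error in \eqref{up2}.

On $T_{Rh}$ we have $b_k=O(h)$, while $a-I$ and $c-1$ are $O(h^2)$. Consequently
\begin{equation}\label{dom}
\int_{B_{Rh}}|\cR_\ep(\Pi_\ep)|+|d_H\Pi_\ep|^2\,dx\le C(1+|\nabla f(z)|^2).
\end{equation}
Since $\int_{T_{Rh}}|\nabla\eta|^2\to0$, the Cauchy-Schwarz inequality allows us to replace $u_\ep$ by $\Pi_\ep$ in this region.

Fix $z$ with distinct $f_i(z)$, and let $t>0$ be small. In $B_{Rh}$, outside the disks $B(p_i,th)$, all the gradients $\nabla_x\Phi_j$ are $O(1/(th))$. This part contributes $o(1)$. In $B(p_i,th)$ the same bound holds for $j\neq i$, and $|\Phi_j|=1$ for these $j$. For the remaining factor,
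\[
h^2\int_{B(p_i,th)}\nabla_x\Phi_i\otimes\nabla_x\Phi_i\,dx\to\pi I .
\]
The potential term contributes $O(h^2)$. In $B(p_i,th)$ we also have $h^{-1}(b_k-h\p_kf_i)=-D_kf_i+O(t)+o(1)$. Letting $t\to0$ and using \eqref{trace}, we obtain
\[
\int_{B_{Rh}}\cR_\ep(\Pi_\ep)+\frac12|d_H\Pi_\ep|^2\,dx\to\frac\pi2\sum_i\big(P(f_i,f_i)+|Df_i|^2\big).
\]
By \eqref{dom} and dominated convergence, \eqref{up2} follows.

\step5 Adding \eqref{up1}, \eqref{up2} and the energy outside $T_\rho$, and using \eqref{budget}, we get
\begin{multline*}
\limsup_{\ep\to0}G_\ep(u_\ep)\le G_0(f)+n|\Sigma|\delta+\Big(\frac12\int_{M\setminus T_\rho}|du|^2-\pi n^2|\Sigma|\,|\log\rho|\Big)\\
+C\int_{T_\rho}(1+|\nabla\eta|^2).
\end{multline*}
Letting $\rho\to0$ completes the proof.
\end{proof}

\section{The proof of Theorem \ref{T.sol}}\label{s.sol}

Let $\zeta$ be a smooth section of $N$ transverse to the zero section. Then $\log|\zeta|\in L^1(\Sigma)$, so $G_0$ is finite at $\{\zeta,2\zeta,\dots,n\zeta\}$. By Theorem \ref{T.main}(b) there is $c_1$ such that, for all small $\ep$, some map satisfies $\bd\le Ch$ and $G_\ep\le c_1$.

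We claim that there is $\delta>0$ such that
\begin{equation}\label{gap}
\ep<\delta,\quad\bd(v)\le\delta,\quad G_\ep(v)\le c_1\qquad\Longrightarrow\qquad\bd(v)\le h/\delta .
\end{equation}
If not, counterexamples for $\delta=1/k$ would form a sequence satisfying \eqref{hyp} with $\bd/h\to\infty$. This sequence would fall under case (ii) of Theorem \ref{T.main}(a), contrary to $n$-stability.

Next, $\bd(v)$ is the supremum of
\[
-\frac12\int_T\nabla_x^\perp\phi\cdot j(v)-n\pi\int_\Sigma\phi(0,z)\,d\sigma
\]
over measurable $\phi$ with $\phi(\cdot,z)\in C_c^\infty(B_{r_0})$ and $|\nabla_x\phi|\le1$. It follows that $\bd$ is sequentially weakly lower semicontinuous and strongly continuous on $H^1(M;\C)$. The direct method gives a minimizer of $F_\ep$ on $\{\bd\le\delta\}$.

For small $\ep$, any such minimizer $u_\ep$ has $G_\ep(u_\ep)\le c_1$. By \eqref{gap}, $\bd(u_\ep)\le h/\delta<\delta$. So $u_\ep$ lies in the interior of the constraint set, and is a local minimizer.

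Finally, recovery sequences are admissible competitors for small $\ep$. Theorem \ref{T.main}(b) therefore gives
\[
\limsup_{\ep\to0}G_\ep(u_\ep)\le\inf G_0+\inf W .
\]
By Theorem \ref{T.main}(a), every sequence $\ep\to0$ has a subsequence along which $\bd_h(u_\ep,f)\to0$, $u_\ep\to u$ in $L^2(M)$, and $G_0(f)+W(u)\le\liminf G_\ep(u_\ep)$. Hence $f$ and $u$ are minimizers, and $G_\ep(u_\ep)\to\min G_0+\min W$. \qed

\end{document}
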